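\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{D}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rk}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Blow-up with small smooth data]{Finite time blow-up for the inhomogeneous MHD and Navier--Stokes systems with small smooth data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the inhomogeneous incompressible MHD and Navier--Stokes systems on $\T^3$ blow up in finite time from small smooth data, for every non-constant smooth viscosity law. The fluid starts at rest, its density is $C^\infty$ and uniformly as close to a constant as we wish, and the force is $C^\infty$ in space and time and arbitrarily small in any prescribed $C^M$ norm. At the blow-up time the density loses every modulus of continuity, while the velocity tends to zero in $W^{1,p}$ for all $p<\infty$. Thus, when the viscosity is variable, there is no small data global regularity theorem with a threshold depending only on the bounds of the density.
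\end{abstract}

\maketitle

\section{Introduction.}

We are concerned with the loss of regularity in the magneto-hydrodynamic system with variable density, viscosity and conductivity:
$$
{\rm(MHD)}\quad\left\{
\begin{aligned}
&\partial_t\rho+u\cdot\nabla\rho=0,\\
&\rho(\partial_tu+u\cdot\nabla u)-\dv\big(2\mu(\rho)Du\big)+\nabla\Pi=\rho f+B\cdot\nabla B,\\
&\partial_tB-\dv\big(\sigma(\rho)^{-1}\nabla B\big)=B\cdot\nabla u-u\cdot\nabla B,\\
&\dv u=\dv B=0,\qquad(\rho,u,B)_{|t=0}=(\rho_0,u_0,B_0).
\end{aligned}\right.
$$
Here $Du$ is the symmetric part of $\nabla u$, and $\mu,\sigma$ are smooth positive functions. For $B_0=0$ this is the inhomogeneous Navier--Stokes system with density-dependent viscosity.

Global weak solutions are due to P.-L. Lions \cite{Li} when $B=0$, and to J.-F. Gerbeau and C. Le Bris \cite{GL} in the presence of a magnetic field. Their regularity is poorly understood, even for an almost constant viscosity; see B. Desjardins \cite{De} and the recent account \cite{PW}. For small data, H. Abidi and M. Paicu obtained the following statement in critical spaces.

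\begin{theo}\label{AP}\cite{AP}
Let $1<p_1\le p_2<\infty$ with $\frac1{p_1}-\frac1{p_2}\le\frac1N<\frac1{p_1}+\frac1{p_2}$. Suppose that
$$
\|\rho_0^{-1}-1\|_{\dot B^{N/p_1}_{p_1,1}}+\|(u_0,B_0)\|_{\dot B^{N/p_2-1}_{p_2,1}}+\|f\|_{L^1(\R_+;\dot B^{N/p_2-1}_{p_2,1})}
$$
is small, and that the gradient part of $f$ lies in $L^2_{loc}(\R_+;\dot B^{N/p_2-2}_{p_2,1})$. Then {\rm(MHD)} has a global solution on $\R^N$, with $u\in L^1(\R_+;\dot B^{N/p_2+1}_{p_2,1})$.
\end{theo}

For constant viscosity and $B=0$, it was understood later that only the bounds of the density matter: see M. Paicu, P. Zhang and Z. Zhang \cite{PZZ}, and R. Danchin and P. B. Mucha \cite{DM}. For variable viscosity, the smallness of the density fluctuation can also be relaxed, but the threshold on the velocity then depends on derivatives of $\mu(\rho_0)$; see \cite{AZ,HW,HLL}. This leaves a basic question. Suppose that all the data are smooth, the velocity and the force are very small, and the density is uniformly close to a constant. Does the solution remain smooth?

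We show on $\T^3=(\R/2\pi\mathbb Z)^3$ that the answer is negative as soon as the viscosity is not constant.

\begin{theo}\label{main}
Let $\rho_*>0$ be such that $\mu'(\rho_*)\ne0$. Let $\varepsilon>0$ and let $M_0\ge1$ be an integer. There exist $T\in(0,\varepsilon]$, $\rho_0\in C^\infty(\T^3)$ and $f\in C_c^\infty((0,\infty)\times\T^3)$ with
$$
\|\rho_0-\rho_*\|_{L^\infty}+\|f\|_{C^{M_0}(\R_+\times\T^3)}\le\varepsilon,
$$
for which {\rm(MHD)} with $u_0=B_0=0$ has a unique smooth solution on $[0,T)$. This solution satisfies $B=0$ and the following properties.

{\rm(i)} $\sup_{t<T}\|u(t)\|_{W^{1,M_0}}\le\varepsilon$, and $\|u(t)\|_{W^{1,p}}\to0$ as $t\to T$ for every $p<\infty$.

{\rm(ii)} There are $t_n\to T$, $\ell_n\to0$ and $c>0$ such that the oscillation of $\rho(t_n)$ on a ball of radius $\ell_n$ is at least $c$. In particular
$$
\limsup_{t\to T}\|\nabla\rho(t)\|_{L^\infty}=\infty,\qquad\int_0^T\|\nabla u(t)\|_{L^\infty}\,dt=\infty,
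$$
and there is no global smooth solution with these data.
\end{theo}

\begin{rk}
The periodic analogue of Theorem \ref{AP} therefore fails if the density is only assumed smooth and close to a constant in $L^\infty$. Moreover, the criteria of Serrin type, valid for constant viscosity \cite{Ki}, fail for every non-constant viscosity law. In fact no bound of $u$ in $L^\infty_tW^{1,p}$ with $p<\infty$ prevents blow-up.
\end{rk}

\begin{rk}
For the homogeneous Navier--Stokes equations, blow-up with a smooth force was obtained recently in \cite{OA}, and an unforced example has been announced by L. Alp\"oge and T. Buckmaster (see \cite{NGS}). Such singularities require data that are large in critical norms, and their velocity is unbounded. Ours occurs at a Reynolds number tending to zero, and inertia is a small perturbation throughout. We use none of these results.
\end{rk}

\begin{rk}
Adding dummy variables gives the theorem on $\T^N$ for all $N\ge3$. We do not treat the dimension two, the whole space, or the case $f=0$.
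\end{rk}

The proof has two parts. Uniqueness is an energy estimate. Existence combines three mechanisms.

First, a viscosity independent of $x_3$ which looks like a checkerboard between the scales $\ell$ and $1$ amplifies vertical shear by a factor $\ell^{-\beta}$. Vertical shear does not deform such a viscosity. Hence a very small smooth force can shake the central region many times.

Second, there are two independent vertical shears. When their amplitudes describe a loop, a short three-dimensional wave of viscosity grows or decays exponentially, according to the orientation of the loop. We let a wave grow along one loop and decay along another. Its mean stress leaves behind a horizontal displacement, which can be prescribed.

Third, these displacements are used to build the checkerboard at the next scale.

Several ideas come from earlier work. Singular exponents of checkerboards go back to R. B. Kellogg \cite{Ke}. The net effect of a loop in Stokes flow is the geometric phase of A. Shapere and F. Wilczek \cite{SW}. Growing negligible seeds at successive scales, with the residual put in the force, is the strategy of D. C\'ordoba and L. Mart\'inez-Zoroa \cite{CM}; see also \cite{ABC}. Prescribing the mean stress of oscillations comes from convex integration \cite{DS}, and pulses whose stress drives a collapse appear in \cite{OA}. The smoothing step is borrowed from the Nash--Moser method \cite{Ha}.

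\section{Preliminaries.}

\subsection{Notation.}
We denote by $\B_r$ the disc of radius $r$ in $\R^2$, and an index $h$ indicates horizontal components. We take $B=0$ and use the unknown $m=\mu(\rho)/\mu(\rho_*)$. For $c_0>0$ small we have $\rho=\mu(\rho_*)\varrho(m)$, where $\varrho$ is smooth and positive on $[1-3c_0,1+3c_0]$. We fix $c_0$ so small that $|m-1|\le2c_0$ implies $|\rho-\rho_*|\le\varepsilon/2$, and that Lemma \ref{solver} holds. The checkerboard is
$$
m_*(y)=1+c_0\sgn\sin(3\arg y),\qquad y\in\R^2 .
$$
Lemma \ref{lens} will associate with $c_0$ two constants $\beta\in(0,\frac12)$ and $\eta>0$.

The solution is built in stages indexed by $n$, and all statements are meant for large $n$. Let $Z$ be a large fixed integer. Stage $n$ is performed at some \emph{order} $M\ge1$, with the parameters
\begin{equation}\label{param}
\begin{gathered}
\ell=Z^{-n},\qquad k=\lfloor\ell^{-\beta/(100M)}\rfloor,\qquad\kappa=k^{-10},\qquad\tau=k^2\kappa^2,\\
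R=k^{-21}\ell^{-1},\qquad\nu=k^{22}\ell^2=\kappa^2R^{-2}.
\end{gathered}
\end{equation}
We write $x=\ell(y,y_3)$ and take $k^{-22}$ as the unit of time. The system becomes
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\partial_tm+u\cdot\nabla m=0,\qquad\dv u=0,\\
&\nu\varrho(m)(\partial_tu+u\cdot\nabla u)-\dv(2mDu)+\nabla p=\varrho(m)F,
\end{aligned}\right.
\end{equation}
and the original force is $f=k^{22}\ell^{-1}F$. Every function will be $2\pi/k$-periodic in $y_3$. Since $k/\ell$ is an integer, it is then $2\pi$-periodic in $x_3$.

\begin{D}
We say that a function $m(y)$ is \emph{steered} to $\widetilde m(y)$ if \eqref{NS} has a smooth solution on a compact time interval, going from $m$ to $\widetilde m$, with the following properties. The fields $u,p,F$ are supported in $|y|\le3R$ and vanish near both ends of the interval. In the original variables,
\begin{equation}\label{small}
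\|f\|_{C^M_{t,x}}+\sup_t\|u(t)\|_{W^{1,M}}\le k^{-1}.
\end{equation}
\end{D}

\subsection{Weighted classes.}
Our functions depend on $y\in\R^2$, and possibly on $t$ and on an angle $\vartheta\in\T$. The mean in $\vartheta$ of $g$ is denoted by $\overline g$. We set
$$
|g|_{s,r}=\max_{j+|\alpha|+l\le s}\ \sup\,\langle y\rangle^{|\alpha|-r}|\partial_t^j\partial_y^\alpha\partial_\vartheta^lg|,\qquad\Gamma_s=\Gamma_s(m)=1+|m|_{s,0}.
$$
The background $m=m(y)$ is smooth and always satisfies
\begin{equation}\label{H1}
|m-1|\le2c_0,\qquad\Gamma_{s_*}\le n^A .
\end{equation}
Here $A$ is a constant, and $s_*=s_*(M)\ge10$ is fixed in Proposition \ref{move}. Interpolation gives $\Gamma_s\Gamma_{s'}\le C\Gamma_{s+s'}$.

For $e>0$ we write $g\in eS^r$, or $g=eS^r$, if there is $d$ such that
\begin{equation}\label{tame}
|g|_{s,r}\le C_sn^{C_s}\,e\,\Gamma_{s+d}\qquad\text{for all }s .
\end{equation}
The loss $d$ depends only on $M$, and $s_*$ will be larger than all the losses. Constants may depend on $M$ and $A$, but never on $n$ or $m$. Note that powers of $n$ are absorbed in this notation, that they are smaller than any positive power of $k$, and that $\log R\le Cn$.

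Estimates of the form \eqref{tame} are tame. By Moser's inequalities (see \cite{Ha}) and \eqref{H1}, they are preserved by products, derivatives, composition with smooth functions, and division by a function larger than $n^{-C}$. They are also preserved by the implicit function theorem when the relevant derivative is larger than $n^{-C}$, and by flows of vector fields of size $eS^1$ during a time at most $n^C/(ke)$.

We call an error \emph{negligible} if, for any prescribed $q$, it can be put in $k^{-q}S^0$ by carrying our expansions sufficiently far. Only one value $q=q(M)$ will be needed.

\subsection{Local rearrangements.}
A \emph{patch} is a disc $P$ with centre $y_0\in\overline\B_1$ and radius $n^{-A'}$, where $A'$ is large in terms of $A$. We denote its concentric dilates by $\lambda P$.

\begin{lem}\label{rearr}
Assume $|\nabla m(y_0)|\ge n^{-A}$. Let $m^0(y,\vartheta)$ belong to $m+k^{-1}S^0$ on $10P$, and be independent of $\vartheta$ outside $2P$.

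{\rm(i)} There is a function $m^1(y)$, equal to $m^0$ outside $2P$ and equimeasurable with $m^0$ on $2P\times\T$. If $m^0-\overline{m^0}\in eS^0$, then $m^1-m^0\in eS^0$.

{\rm(ii)} Let $m^1$ be any function with these three properties, where $e\le k^{-1}$. Then $m^0$ is transported to $m^1$ in unit time by a divergence free field in $eS^0$, supported in $10P\times\T$. This field is planar and Hamiltonian if $m^0$ does not depend on $\vartheta$.
\end{lem}

\begin{proof}
Rotate the axes so that $\nabla m(y_0)$ points in the direction $y_1$. The gradient of $m$ is almost constant on $10P$. So the level sets of $m^i$ which meet $2P$ are graphs $y_1=X^i(c,y')$, with $y'=(y_2,\vartheta)$ and $\partial_cX^i\ge n^{-C}$. Equimeasurability means that $\int(X^1-X^0)\,dy'=0$ for each $c$. For (i), take $X^1=\overline{X^0}$.

For (ii), put $X=(1-t)X^0+tX^1$. Integrating in $\vartheta$ and in $y_2$, we solve $\dv_{y'}\Xi=X^0-X^1$ with $\Xi$ compactly supported. Define
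$$
u'=\partial_c\Xi/\partial_cX,\qquad u_1=\partial_tX+u'\cdot\nabla_{y'}X .
$$
This field carries each graph along the homotopy. It is divergence free because $\partial_t\partial_cX+\dv_{y'}(\partial_cX\,u')=0$. In the planar case it has a compactly supported stream function.
\end{proof}

\section{Estimates for the Stokes and transport equations.}

\subsection{Planar equations.}

\begin{lem}\label{solver}
If $c_0$ is small enough, the following holds under \eqref{H1}.

{\rm(i)} Let $G\in eS^{-1/2}$ be supported in $\B_{4R}$. The planar Stokes system $-\dv(2mDv)+\nabla p=\dv G$, $\dv v=0$, has a solution $v\in eS^{1/2}$, $p\in eS^{-1/2}$, linear in $G$. The same is true for $-\dv(m\nabla v)=\dv G$. If $G=-2mDv_0$, with $v_0$ divergence free and supported in $\B_2$, then $v=v_0$.

{\rm(ii)} Let $y_0\in\R^2$ and $L^2_{y_0}=L^2(|y-y_0|^{-3}dy)$. For $G\in L^2_{y_0}$, the equation $-\dv(m\nabla v)=\dv G$ has a unique solution, up to constants, with $\nabla v\in L^2_{y_0}$. Moreover $\|\nabla v\|_{L^2_{y_0}}\le C\|G\|_{L^2_{y_0}}$. In particular, let $G\in eS^0$, or let $G\in eS^{1/2}$ be supported in $\B_{4R}$. Then there is a solution $v\in eS^{3/2}$ which vanishes at the origin together with its gradient.
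\end{lem}

\begin{proof}
(i) For $m=1$, the map $G\mapsto(\nabla v,p)$ is a Calder\'on--Zygmund operator. It is therefore bounded on $L^2(\langle y\rangle^{-1}dy)$, since the weight is in the class $A_2$ \cite[Chapter V]{St}. A Neumann series in $m-1$ gives existence and uniqueness in this space. The norm of $G$ costs a factor $\sqrt{\log R}$. We normalize $v$ to have mean zero on $\B_3\setminus\B_2$. Interior Schauder estimates on the discs with centre $y$ and radius $\langle y\rangle/4$ then give \eqref{tame}.

(ii) For $m=1$, use the variables $\log|y-y_0|$ and $\arg(y-y_0)$, and take the Fourier transform. After conjugation by the weight, the symbol of the Laplacian is $(\frac32+i\zeta)^2-j^2$ with $\zeta\in\R$ and $j\in\mathbb Z$. Its modulus is comparable to $1+\zeta^2+j^2$. This proves the claim for $m=1$, and a Neumann series gives the general case. For the last assertion, replace $G$ by $G-G(0)$ and argue as in (i).
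\end{proof}

Apply (ii) with $G=(m-m(y_0))e_j$, $j=1,2$. We obtain a map $W^{y_0}:\R^2\to\R^2$ with
$$
\dv(m\nabla W^{y_0}_j)=0,\qquad W^{y_0}(y_0)=0,\qquad\nabla W^{y_0}-I\in L^2_{y_0}.
$$
In particular $\nabla W^{y_0}(y_0)=I$. We write $W=W^0$. By uniqueness, $W=W(y_0)+\nabla W(y_0)W^{y_0}$. Differentiating at the origin gives $\nabla W(y_0)^{-1}=\nabla W^{y_0}(0)$. Hence
\begin{equation}\label{det}
|\nabla W|+|(\nabla W)^{-1}|\le n^C\quad\text{on }\B_2 .
\end{equation}
The next lemma expresses the amplification: the gradient of $W$ decays at infinity.

\begin{lem}\label{lens}
There are $\beta\in(0,\frac12)$ and $\eta>0$, depending only on $c_0$, such that $W\in S^{1-\beta}$ whenever, for some fixed $r_0$,
\begin{equation}\label{H2}
\|m-m_*\|_{L^1(\B_r)}\le\eta r^2\quad\text{for all }r\ge r_0 .
\end{equation}
\end{lem}

\begin{proof}
We first look for solutions $|y|^\alpha h(\arg y)$ of $\dv(m_*\nabla v)=0$. The transfer matrix of the equation $-(m_*h')'=\alpha^2m_*h$ over two sectors has half trace $1-2(1-c_0^2)^{-1}\sin^2(\pi\alpha/3)$. Periodicity thus requires
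$$
\sin^2(\pi\alpha/3)=(1-c_0^2)\sin^2(\pi j/3),\qquad j\in\{0,1,2\}.
$$
The least positive exponent $\alpha_1$ is less than $1$, and all the larger ones exceed $2$. Put $\beta=(1-\alpha_1)/2$.

For a non-constant solution $v$ of $\dv(m\nabla v)=0$, let $E(r)=\int_{\B_r}m|\nabla v|^2$. We claim that for some large $L$, and $\eta$ small,
\begin{equation}\label{three}
E(Lr)\ge L^{2-2\beta}E(r)\quad\Longrightarrow\quad E(L^2r)>L^{7/2}E(Lr)\qquad(r\ge r_0).
\end{equation}
If $m=m_*$, then $E(r)$ is a sum of terms $c_\alpha^2r^{2\alpha}$. Under the hypothesis, the exponent $\alpha_1$ contributes at most $L^{-2\beta}E(Lr)$ to $E(Lr)$. So $E(L^2r)\ge\frac12L^4E(Lr)$, which gives \eqref{three}.

Suppose that \eqref{three} fails for a sequence of coefficients with $\eta\to0$. Rescale to $r=1$ and $E(L)=1$. The solutions converge weakly in $H^1(\B_{L^2})$ to a solution for $m_*$. By Caccioppoli's inequality the convergence is strong in $H^1(\B_L)$. The limit violates \eqref{three}, a contradiction.

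For $v=W_j$ we know that $E(r)\le n^Cr^3$ when $r\ge1$. If the hypothesis of \eqref{three} held once, iteration would contradict this bound. Hence $E(r)\le n^Cr^{2-2\beta}$, and interior estimates conclude the proof.
\end{proof}

At each point $y$ we introduce the cubic form in $\xi\in\R^2$
$$
\cC(\xi)=(\xi\cdot\nabla W_1)(\xi\cdot\nabla^2W_2\,\xi)-(\xi\cdot\nabla W_2)(\xi\cdot\nabla^2W_1\,\xi).
$$

\begin{D}
The function $m$ is \emph{admissible} if it satisfies \eqref{H1}, \eqref{H2} and
\begin{equation}\label{H3}
|\nabla m|\ge n^{-A},\qquad|\cC|\ge n^{-A}\qquad\text{on }\overline\B_1 .
\end{equation}
\end{D}

If $\widetilde m$ is a second coefficient, then $\widetilde W-W$ is the solution given by Lemma \ref{solver}(ii) for $\widetilde m$ and $G=(\widetilde m-m)\nabla W$. Consequently, under \eqref{H1} and \eqref{H2},
\begin{equation}\label{stab}
|\widetilde\cC-\cC|\le n^C|\widetilde m-m|_{2,0}\quad\text{on }\overline\B_1 .
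\end{equation}

\subsection{Waves on an oscillating shear.}
Let $m$ be admissible and let $P$ be a patch. Given a curve $a(t)\in\R^2$, set $w_0=\dot a\cdot W$. The field $w_0e_3$ is a Stokes flow which leaves $m$ invariant. The linearized operator acts on triples $U=(m',v,p)$ with $\dv v=0$:
$$
\cL U=\Big(-\dv\big(2mDv+2m'D(w_0e_3)\big)+\nabla p,\ \ (\partial_t+w_0\partial_3)m'+v\cdot\nabla m\Big).
$$
We put $\vartheta=k(y_3-a\cdot W)$ and
$$
\xi=-\nabla(a\cdot W),\quad H=\nabla\xi,\quad\Lambda=1+|\xi|^2,\quad Y=\xi/\Lambda,\quad g=\nabla\log m .
$$
In the variables $(t,y,\vartheta)$, the operators $\nabla_h$, $\partial_3$ and $\partial_t+w_0\partial_3$ become $\nabla_y+k\xi\partial_\vartheta$, $k\partial_\vartheta$ and $\partial_t$. For fixed $y$ we define two differential forms on the plane of $a$:
$$
\omega=\frac{(g\cdot\xi)^2}{\Lambda^3}\,d\Lambda-\frac{2\,g\cdot dH\,\xi}{\Lambda^2}+\frac{4(g\cdot\xi)\,\xi\cdot dH\,\xi}{\Lambda^3},\qquad\mathsf s=\xi\otimes dY+dY\otimes\xi .
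$$
The first will govern the growth of a wave, and the second its mean stress.

\begin{lem}\label{loops}
There are three oriented circles $L_0,L_1,L_2$ in $\{|a|\le n^C\}$ such that the functions $\gamma_j=\oint_{L_j}\omega$ and $\mathsf t_j=\gamma_j^{-1}\oint_{L_j}\mathsf s$ have the following properties on $P$. We have $\gamma_j\ge n^{-C}$. The matrices $\mathsf t_1-\mathsf t_0$ and $\mathsf t_2-\mathsf t_0$ form a basis of the traceless symmetric matrices, with determinant at least $n^{-C}$ in modulus.
\end{lem}

\begin{proof}
By \eqref{det}, the map $a\mapsto\xi$ is a linear isomorphism. We identify two-forms with their coefficient in $da_1\wedge da_2$. Differentiation gives
$$
d\mathsf s=-\frac{d(\xi\otimes\xi)\wedge d\Lambda}{\Lambda^2}=-\frac{2\det\nabla W}{\Lambda^2}\begin{pmatrix}2\xi_1\xi_2&\xi_2^2-\xi_1^2\\\xi_2^2-\xi_1^2&-2\xi_1\xi_2\end{pmatrix}
$$
and
$$
\Lambda^4d\omega=-24(g\cdot\xi)\,\cC(\xi)+\Lambda\,\mathsf P(\xi),
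$$
where $\mathsf P$ is a polynomial of degree at most two. Indeed, the only term of $d\omega$ with denominator $\Lambda^4$ comes from differentiating $\Lambda^{-3}$ in the last term of $\omega$.

Work at the centre of $P$, with the polynomials $P_0=\Lambda^4d\omega$, $P_1=\Lambda^4d\mathsf s_{11}$ and $P_2=\Lambda^4d\mathsf s_{12}$. The last two are independent and divisible by $\Lambda$. No nonzero homogeneous polynomial is divisible by $\Lambda$. By equivalence of norms in finite dimension and \eqref{H3}, the distance from $P_0$ to the multiples of $\Lambda$ of degree at most six is at least $n^{-C}$. Hence the polynomial
$$
\det\big(P_i(\xi^j)\big)\,P_0(\xi^0)P_0(\xi^1)P_0(\xi^2)
$$
has modulus at least $n^{-C}$ at some point $(\xi^0,\xi^1,\xi^2)\in\B_1^3$.

Take for $L_j$ a circle around the value of $a$ corresponding to $\xi^j$. Choose its radius to be a sufficiently negative power of $n$, and orient it so that $\gamma_j>0$. The conclusion follows from Stokes' formula, and it extends to $P$ when $A'$ is large.
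\end{proof}

Fix $A''$ such that $\gamma_j\ge n^{2-A''}$. A \emph{window} of type $(i,j)$ is an interval $|t-t_*|\le k^2n^{A''}$ on which $a$ behaves as follows. It vanishes near both ends. It runs along $L_i$ with period one before $t_*$, and along $L_j$ in the reverse direction after $t_*$. The three transitions take bounded time, and each derivative of $a$ is bounded by a power of $n$.

We denote by $\cW$ the class of trigonometric polynomials in $\vartheta$ with bounded degree and mean zero, supported in $P$, which satisfy \eqref{tame} on the window with $e=1$ and the extra factor
$$
\exp\big(-c\,n^{2-A''}k^{-2}|t-t_*|\big).
$$
At the ends of the window this factor equals $e^{-cn^2}$, and so it is negligible.

\begin{lem}\label{wave}
{\rm(i)} For a source $\mathsf F\in e\cW$ with $e\le1$, there is $U\in k^2e\cW$, linear in $\mathsf F$, such that $\cL U-\mathsf F$ is negligible.

{\rm(ii)} For a real function $\mathsf a(y)\in S^0$ supported in $P$, there is a real $U=(m',v,p)\in\cW$ such that $\cL U$ is negligible, $v\in k^{-1}\cW$, and
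\begin{equation}\label{stress}
\int\overline{2m'(Dv)_{hh}}\,dt=k^2m\,\mathsf a^2(\mathsf t_i-\mathsf t_j)+kS^0 .
\end{equation}
In both cases $v$ and $p$ vanish at the times when $\dot a$ and the momentum source vanish.
\end{lem}

\begin{proof}
We treat one harmonic $e^{il\vartheta}$ at a time, and put $\lambda=lk$. Write $m'=m\theta$, $\theta=\phi e^{il\vartheta}$, $p=m\pi$ and $\mathsf S=2D(w_0e_3)$. Since $\dv(m\mathsf S)=0$, the equation $\cL U=0$ reads
$$
-\Delta v+\nabla\pi=\mathsf S\nabla\theta+2(Dv)g-\pi g,\qquad\partial_t\theta+w_0\partial_3\theta+g\cdot v=0 .
$$

\emph{The momentum equation.} Let $\hat\xi=(\xi,1)$ and $\cG=\Lambda^{-1}(I-\hat\xi\otimes\hat\xi/\Lambda)$. We expand $v=e^{il\vartheta}\sum_{r\ge1}\lambda^{-r}v_r$ and $\pi=e^{il\vartheta}\sum_{r\ge0}\lambda^{-r}\pi_r$. At each order, $\Lambda v_r+i\pi_{r-1}\hat\xi$ and $\hat\xi\cdot v_r$ are given by the preceding terms, and this determines $v_r$ and $\pi_{r-1}$. These are differential expressions in $y$ of $\phi$ and of the momentum source. The source contributes to $v$ at order $\lambda^{-2}$. We truncate the series at a high order. Since $\partial_3=i\lambda$, the negligible divergence can be removed exactly by changing the third component of $v$.

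Without source, and using $\dot\xi=-\nabla w_0$, we find
$$
v_1=i\phi\,\mathbf b,\qquad\mathbf b=\cG\mathsf S\hat\xi,\qquad\mathbf b_h=-\partial_tY,\qquad\pi_0=-\phi\,\dot\Lambda/\Lambda,
$$
and
$$
v_2=\partial_{\xi_r}\mathbf b\,\partial_r\phi+\phi\Big(\tfrac12H:\partial_\xi^2\mathbf b+\partial_{\xi_r}\cG\,(\partial_r\mathsf S)\hat\xi\Big)-\phi\,\cG\Big((g\cdot\xi)\mathbf b-\frac{\dot\Lambda}\Lambda g\Big).
$$
Here we sum over $r=1,2$, and derivatives in $\xi$ are taken at fixed $\mathsf S$. The terms without $g$ are the usual expansion of the Stokes multiplier $\cG$ on an oscillating function. Now $\partial_{\xi_r}\mathbf b_h=-\partial_t\partial_{\xi_r}Y$. With $\dot H=-\nabla^2w_0$ we also have
$$
\begin{aligned}
\tfrac12H:\partial_\xi^2\mathbf b_h&=-\partial_t\big(\tfrac12H:\partial_\xi^2Y\big)-\frac{2\dot H\xi+\xi\tr\dot H}{\Lambda^2}+\frac{4(\xi\cdot\dot H\xi)\xi}{\Lambda^3},\\
\big(\partial_{\xi_r}\cG\,(\partial_r\mathsf S)\hat\xi\big)_h&=\frac{4\dot H\xi+\xi\tr\dot H}{\Lambda^2}-\frac{8(\xi\cdot\dot H\xi)\xi}{\Lambda^3},\\
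g\cdot\cG\Big((g\cdot\xi)\mathbf b-\frac{\dot\Lambda}\Lambda g\Big)&=\partial_t\Big(\frac{|g|^2}\Lambda-\frac{(g\cdot Y)^2}2\Big)+\frac{(g\cdot\xi)^2\dot\Lambda}{\Lambda^3}.
\end{aligned}
$$
It follows that $-g\cdot v_2=\partial_t\mathbf C\cdot\nabla\phi+(\partial_tC+\omega(\dot a))\phi$, with $\mathbf C,C\in S^0$ on $P$.

\emph{The transport equation.} Let $\gamma(t,y)$ pass smoothly from $\gamma_i(y)$ for $t<t_*-1$ to $-\gamma_j(y)$ for $t>t_*+1$. By periodicity, $\omega(\dot a)-\gamma$ is the time derivative of an element of $S^0$. We absorb it in $C$. The transport equation becomes
\begin{equation}\label{ode}
\partial_t\phi=\frac i\lambda\partial_t(g\cdot Y)\phi+\frac1{\lambda^2}\big(\partial_t\mathbf C\cdot\nabla+\partial_tC+\gamma\big)\phi+\frac1{\lambda^3}\mathcal P\phi+G .
\end{equation}
Here $\mathcal P$ is a differential operator in $y$ with coefficients in $S^0$, and $G$ comes from the source and has size $e$. We set
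$$
\phi=e^{ig\cdot Y/\lambda}\big(1+\lambda^{-2}(\mathbf C\cdot\nabla+C)\big)\phi^0,\qquad\partial_t\phi^0=\lambda^{-2}\gamma\phi^0+e^{-ig\cdot Y/\lambda}G,
$$
with $\phi^0(t_*)=0$. The equation for $\phi^0$ is damped in both directions away from $t_*$. By Duhamel's formula, $\phi^0$ has size $k^2e$ and has the decay required in $\cW$. Substitution in \eqref{ode} leaves an error of size $k^{-1}e$. Repeating this step proves (i).

For (ii), take $l=1$, $G=0$ and $\phi^0(t_*)=\mathsf a$. The error has size $k^{-3}$, and removing it changes $\phi$ by a term of size $k^{-1}$. We then add the complex conjugate. To leading order $2Dv=-\theta(\hat\xi\otimes\mathbf b+\mathbf b\otimes\hat\xi)$ and $\overline{\theta^2}=2|\phi^0|^2$. Thus
$$
\overline{2m'(Dv)_{hh}}=2m\,\mathsf a^2\exp\Big(\frac2{k^2}\int_{t_*}^t\gamma\Big)\,\mathsf s(\dot a)+k^{-1}S^0 .
$$
Replacing $\mathsf s(\dot a)$ by its average over a period changes the time integral by an element of $S^0$, as an integration by parts shows. The two exponentials then integrate to $k^2/(2\gamma_i)$ and $k^2/(2\gamma_j)$, up to $S^0$. This gives \eqref{stress}.
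\end{proof}

\section{Proof of Theorem \ref{main}.}

\subsection{Uniqueness.}
For a smooth solution, the energy estimate for the linear equation on $B$ gives $B=0$. Let $(\delta\rho,\delta u)$ be the difference of two smooth solutions $(\rho^i,u^i)$ on a compact time interval. Their derivatives are bounded there, and $|\mu(\rho^1)-\mu(\rho^2)|\le C|\delta\rho|$. Testing the equations by $\delta\rho$ and $\delta u$ gives
$$
\frac d{dt}\int\big(\delta\rho^2+\rho^1|\delta u|^2\big)+c\int|\nabla\delta u|^2\le C\int\big(\delta\rho^2+\rho^1|\delta u|^2\big).
$$
The two solutions coincide by Gronwall's lemma.

\subsection{Existence.}
The main step is to produce a small prescribed horizontal displacement. It is important that the estimate of the error loses no derivative.

\begin{prop}\label{move}
For each $M$ there is $s_*$ with the following property. Let $m$ be admissible and let $P$ be a patch. Let $\psi$ be supported in $\frac12P$, with $\|\psi\|_{C^s}\le C_sn^{C_s}$ for all $s$. Then $m$ can be steered, in a time at most $n^Ck^2$, to $m\circ\Psi$. Here $\Psi$ is an area preserving diffeomorphism, and
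\begin{equation}\label{noloss}
|\Psi-\id+\tau\nabla^\perp\psi|_{s,1}\le C_sn^{C_s}\,\tau k^{-1/2}\,\Gamma_s\qquad\text{for all }s\ge1 .
\end{equation}
\end{prop}

The proof occupies the next three paragraphs.

\subsubsection*{Construction of an approximate solution.}
By Lemma \ref{loops} we can write
$$
-2D\nabla^\perp\psi=c_1(\mathsf t_1-\mathsf t_0)+c_2(\mathsf t_2-\mathsf t_0),\qquad c_1,c_2\in S^0 .
$$
Let $c_*=n^C\ge1+2\sup|c_j|$, and let $\chi$ be a cut-off supported in $P$ and equal to one on $\frac12P$. We use four consecutive windows, of types $(1,0)$, $(0,1)$, $(2,0)$, $(0,2)$. The corresponding amplitudes $\mathsf a$ are
$$
\chi\sqrt{c_*+c_1},\qquad\chi\sqrt{c_*},\qquad\chi\sqrt{c_*+c_2},\qquad\chi\sqrt{c_*}.
$$
Let $U^0$ be $\kappa$ times the wave of Lemma \ref{wave}(ii) on each window. By \eqref{stress}, its total stress is
\begin{equation}\label{total}
-2\tau mD\nabla^\perp\psi+\tau k^{-1}S^0 .
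\end{equation}
Waves are defined separately on each window. They have negligible jumps at the junctions, where $a=0$.

In this paragraph all bounds are taken on $\B_{4R}$, and equations are only required on $\B_{3R}$. Before using Lemma \ref{solver} we multiply $G$ by a cut-off between these discs. We write a function $h$ as the divergence of $y\int_0^1h(sy)s\,ds$. This operation maps $S^r$ to $S^{r+1}$ for $r>-2$.

We first correct the shear for inertia. Put $W^{(0)}=W$, and solve $\dv(m\nabla W^{(l)})=\varrho(m)W^{(l-1)}$ by Lemma \ref{solver}(ii). On $\B_{4R}$ we have $S^{2-\beta}\subset R^{3/2-\beta}S^{1/2}$ and $S^{3/2}\subset R^{1/2+\beta}S^{1-\beta}$. Hence Lemma \ref{lens} and induction give $W^{(l)}\in R^{2l}S^{1-\beta}$. Define the long finite sum
$$
w=\sum_{l\ge0}\nu^l\partial_t^{l+1}a\cdot W^{(l)}=w_0+w_1 .
$$
Since $\nu R^2=\kappa^2$, we have $w_1\in\kappa^2S^{1-\beta}$, and $\nu\varrho(m)\partial_tw-\dv(m\nabla w)$ is negligible.

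We look for a solution with viscosity $m+m'$ and velocity $u=we_3+v$. Up to a negligible term, \eqref{NS} with $F=0$ becomes $\cL U=\mathcal Q(U)$, where
$$
\begin{aligned}
\mathcal Q_1&=\dv\big(2m'D(v+w_1e_3)\big)-\nu\big[\varrho(m+m')(\partial_tu+u\cdot\nabla u)-\varrho(m)\partial_tw\,e_3\big],\\
\mathcal Q_2&=-v\cdot\nabla m'-w_1\partial_3m' .
\end{aligned}
$$
We replace $\varrho(m+m')$ by its Taylor polynomial in $m'$ of high degree.

Let us say that $U$ has \emph{size} $e$ if
$$
U-\overline U\in e\cW,\qquad\overline v\in eS^{1/2},\qquad\overline{m'},\,\overline p\in eS^{-1/2}.
$$
A source has size $e$ if its oscillating part is in $e\cW$ and its mean is $(\dv G,G')$ with $G,G'\in eS^{-1/2}$. The mean of the linear system is triangular:
$$
\begin{gathered}
-\dv(2mD\overline v_h)+\nabla\overline p=\dv G_h,\qquad\dv\overline v_h=0,\\
\partial_t\overline{m'}=G'-\overline v_h\cdot\nabla m,\qquad-\dv(m\nabla\overline v_3)=\dv(G_3+\overline{m'}\nabla w_0).
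\end{gathered}
$$
We solve it by Lemma \ref{solver}(i) and an integration in time, with $\overline{m'}=0$ initially. Together with Lemma \ref{wave}(i), this defines a linear operator $\mathcal K$ which inverts $\cL$ up to negligible errors and multiplies sizes by $k^2$. Note that $\overline v_h$ does not lose this factor.

Let $U$ and $\widetilde U$ have size $\kappa$, and let their difference have size $e$. Then $\mathcal Q(U)-\mathcal Q(\widetilde U)$ has size $k^2\kappa e$. Indeed, each derivative of a wave costs at most a factor $k$. The means of the inertial terms lie in $\nu k^2eS^{1/2}$, which is contained in $\kappa^2k^2eS^{-3/2}$. All the other terms contain a factor of size $\kappa$.

Since $\mathcal Q(0)=0$, the iteration $U^{l+1}=U^0+\mathcal K\mathcal Q(U^l)$ gains $k^4\kappa=k^{-6}$ at each step. After finitely many steps we obtain $U$ such that $\cL U-\mathcal Q(U)$ is negligible. Moreover $U-U^0$ has size $k^4\kappa^2$, and $U-U^1$ has size $k^8\kappa^3=k^{-2}\kappa^2$. By induction, the velocity and the pressure vanish wherever $a$ is locally constant.

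The mean horizontal velocity of $U^1$ is generated by the stress of $U^0$, up to inertial terms of size $\kappa^3$. From \eqref{total} and the last assertion of Lemma \ref{solver}(i), we get
\begin{equation}\label{mean}
\overline v_h\in\kappa^2S^{1/2},\qquad\int\overline v_h\,dt=\tau\nabla^\perp\psi+\tau k^{-1}S^{1/2}.
\end{equation}
The wave velocity lies in $\kappa k^{-1}\cW$. So the mean of $\mathcal Q_2$, which is $-\dv_y\overline{v_hm'}$, has size $\kappa^2k^{-1}$. At the final time we therefore have
\begin{equation}\label{meanm}
\overline{m'}=-\tau\nabla^\perp\psi\cdot\nabla m+\tau k^{-1}S^{-1/2}.
\end{equation}

\subsubsection*{The exact solution and its force.}
Normalize the stream function of $\overline v_h$ to have mean zero on $\B_3\setminus\B_2$. Multiply it, together with $w$, $\overline v_3$ and $\overline p$, by a cut-off equal to one on $\B_R$ and supported in $\B_{2R}$. We keep the notation $u$ for the resulting divergence free field. Let $m^{\rm ex}$ be the exact solution of the transport equation with velocity $u$ and initial value $m$. We \emph{define} $F$ by \eqref{NS}, with $m^{\rm ex}$ in place of $m$.

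In the variables $(y,\vartheta)$ the transporting field is $(v_h,\,k(w_1+v_3+\xi\cdot v_h))$. It preserves $dy\,d\vartheta$. On $10P$ it lies in $k\kappa S^0$, and it acts for a time at most $n^Ck^2$, so its flow is close to the identity. Outside $2P$, the function $m^{\rm ex}$ does not depend on $\vartheta$, and it coincides with the function $m^\flat$ transported by the mean horizontal velocity alone. Hence $m^{\rm ex}\in S^0$.

The difference $m^{\rm ex}-m-m'$ solves a transport equation whose data, source and jumps are negligible on $\B_R$. It is therefore negligible on $\B_{R/2}$, and so is $F$. In that region each derivative in the original variables costs at most $k^{23}\ell^{-1}$, which is bounded by a power of $k$ depending on $M$. So $f$ is $O(k^{-2})$ in $C^M$ there, for a suitable $q(M)$.

For $|y|\ge R/2$ we estimate the terms of \eqref{NS} separately. We have $u\in S^{1-\beta}$, $p\in S^{-1/2}$ and $\nu R^2\le1$, so that $F\in S^{-1-\beta}$. For $j+|\alpha|\le M$, this gives in the original variables
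$$
|\partial_t^j\partial_x^\alpha f|\le n^Ck^{22}\ell^{-1}R^{-1-\beta}(\ell R)^{-|\alpha|}k^{22j}\le n^Ck^{43+22M}R^{-\beta}\le k^{-2}.
$$
We used $R^\beta\ge k^{100M-11}$, which follows from \eqref{param}. Finally the original velocity satisfies $|\nabla u|\le k^{23}\langle y\rangle^{-\beta}$. Its $W^{1,M}$ norm is at most $Ck^{23}\ell^{\min(\beta,1/M)}\le k^{-2}$. Thus \eqref{small} holds.

The same bound \eqref{small} holds for any motion supported in $|y|\le3R$ whose velocity is $O(k^{-q})$ together with $M+2$ derivatives, if we take $p=0$ and $q$ large. We now append two such motions, each slowed down so as to start and end at rest.

\subsubsection*{Return to a planar state, and smoothing.}
At the final time, $m^{\rm ex}$ differs from its mean by a negligible function supported in $2P$. By Lemma \ref{rearr}, a motion with negligible velocity brings it to a function $m^\sharp(y)$.

The functions $m^\sharp$ and $m^\flat$ agree outside $2P$. Both are rearrangements of $m$, so they are equimeasurable on $2P$. By \eqref{mean} and \eqref{meanm}, their difference is in $\tau k^{-1}S^0$. Lemma \ref{rearr}(ii) joins them by a Hamiltonian flow of that size, which we spread over a time $k^2$. Concatenate it with the flow which defines $m^\flat$. We find that $m^\sharp$ is the image of $m$ under the flow of a Hamiltonian $\mathsf h(t,y)$, during a time at most $n^Ck^2$. This Hamiltonian is supported in $\B_{2R}$, and
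\begin{equation}\label{ham}
\mathsf h\in\kappa^2S^2,\qquad\int\mathsf h\,dt-\tau\psi\in\tau k^{-1}S^2 .
\end{equation}

Let $d=d(M)$ be the loss of derivatives in \eqref{ham}, and put $\Theta=k^{1/(2d+6)}$. Define a smoothing operator $J$ by a dyadic partition of unity in $\langle y\rangle$. On the piece $\langle y\rangle\sim2^i$ we convolve at the scale $2^i/\Theta$ with a compactly supported kernel of integral one, whose moments of orders $1$ to $N$ vanish. Then
$$
|Jh|_{s+j,2}\le C\Theta^j|h|_{s,2},\qquad|h-Jh|_{s,2}\le C\Theta^{-N}|h|_{s+N,2},
$$
where only spatial derivatives are counted; the operator $J$ commutes with $\partial_t$. We choose $N$ so large that $\Theta^{-N}R^2\le k^{-q-10}$. We then choose $s_*$ larger than $M+N+10$ plus all the losses met so far.

By \eqref{H1}, the flows of $\mathsf h$ and $J\mathsf h$ differ by an isotopy whose velocity is $O(k^{-q})$ with $M+2$ derivatives. We perform this isotopy. The final state is exactly $m\circ\Psi$, where $\Psi^{-1}$ is the flow of $J\mathsf h$ at the final time.

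It remains to prove \eqref{noloss}. Since $\Theta^{d+3}=k^{1/2}$, we deduce from \eqref{ham} that
$$
\int|J\mathsf h|_{s+3,2}\,dt\le C_sn^{C_s}\tau k^{1/2}\Gamma_s,\qquad\Big|\int J\mathsf h\,dt-\tau\psi\Big|_{s+1,2}\le C_sn^{C_s}\tau k^{-1/2}\Gamma_s .
$$
In the second bound we also used the smoothness of $\psi$ to estimate $J\psi-\psi$. The map $\Psi$ differs from $\id-\int\nabla^\perp J\mathsf h\,dt$ by a quadratic term, bounded by $C_sn^{C_s}\tau^2k\Gamma_s$. As $\tau=k^{-18}$, this proves Proposition \ref{move}.\hfill$\square$

\subsubsection*{Following an isotopy.}

\begin{prop}\label{iso}
Let $\psi_t$, $0\le t\le1$, be a Hamiltonian supported in $\B_1$, and let $\Phi_t^{-1}$ be the flow of $\nabla^\perp\psi_t$. Assume that each derivative in $(t,y)$ of $\psi_t$ and of $\Phi_t^{\pm1}$ is bounded by a power of $n$. Assume that all the functions $m\circ\Phi_t$ are admissible, with $\eta/2$ in place of $\eta$. Then $m$ can be steered to $m\circ\Phi_1\circ(\id+\zeta)$, in a time at most $k^{-1}$ in the original variables. For each $s\ge1$, and $n$ large in terms of $s$,
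\begin{equation}\label{zeta}
|\zeta|_{s,1}\le C_sn^{C_s}k^{-1/2}\Gamma_s(m).
\end{equation}
\end{prop}

\begin{proof}
Suppose that after $j$ steps the state is $m\circ X_j\circ\Phi_{j\tau}$, with $X_0=\id$. Split $\psi_{j\tau}$, by a partition of unity, into at most $n^C$ pieces supported in halves of patches. Apply Proposition \ref{move} to each piece in turn.

The composite map $\Psi$ satisfies \eqref{noloss} with $\psi=\psi_{j\tau}$, because the cross terms contain $\tau^2$. The map $\Phi_{j\tau}^{-1}\circ\Phi_{(j+1)\tau}$ also equals $\id-\tau\nabla^\perp\psi_{j\tau}$, up to $O(\tau^2)$. We have $X_{j+1}=X_j\circ\Phi_{j\tau}\circ\Psi\circ\Phi_{(j+1)\tau}^{-1}$. The chain rule and interpolation give
$$
|X_{j+1}-\id|_{s,1}\le|X_j-\id|_{s,1}+C_sn^{C_s}\tau k^{-1/2}\big(\Gamma_s(m)+|X_j-\id|_{s,1}\big).
$$
By the discrete Gronwall lemma, $X_j-\id$ obeys \eqref{zeta} for $j\le1/\tau$. Taking $s=s_*$ and using \eqref{stab}, we see that all the intermediate states are admissible with exponent $A+1$. This justifies the induction. The total time is $n^Ck^2\tau^{-1}k^{-22}\le k^{-1}$. Conjugating $X_{1/\tau}$ by $\Phi_1$ gives $\zeta$.
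\end{proof}

The condition on $\cC$ in \eqref{H3} excludes a set of codimension four, whereas $(t,y)$ has only three dimensions. We enforce it by a small ripple. Let $\chi_0$ be a cut-off equal to one on $\B_{3/2}$ and supported in $\B_2$, and let $\mathbf e_j=(j,1)$. For $z\in\mathbb C^4$, let $\Sigma_z$ be the time one flow of the Hamiltonian
$$
\lambda^{-1}\chi_0(y)\,{\rm Re}\sum_{j=1}^4z_je^{i\lambda\mathbf e_j\cdot y}.
$$

\begin{lem}\label{generic}
Assume $|m-1|\le2c_0$ and $\Gamma_{10}\le n^A$. Assume that $\partial_1m\ge n^{-A}$ and $|\partial_2m|\le\frac18\partial_1m$ on $\overline\B_1$. There are powers $\lambda$, $r$, $\epsilon$ of $n$, with exponents depending only on $A$, such that $|\Sigma_z-\id|_{11,1}\le n^{-11}$ for $|z|\le r$, and the following holds.

Let $\Phi_t$ be an area preserving isotopy supported in $\B_1$, bounded in $C^{10}_{t,y}$ by a fixed constant. Then, for all $z$ in the ball $|z|\le r$ outside a set of relative measure $1/100$, the cubic form of $m\circ\Sigma_z\circ\Phi_t$ has norm at least $\epsilon$ on $\overline\B_1$, for all $t\in[0,1]$.
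\end{lem}

\begin{proof}
Fix $t$, and write $\widetilde m=m\circ\Phi_t$, with harmonic coordinates $W$. The differential at $z=0$ of the coefficient is ${\rm Re}\sum z_j\alpha_je^{i\lambda\varphi_j}$, where $\varphi_j=\mathbf e_j\cdot\Phi_t$. On $\overline\B_1$ we have $|\alpha_j|=|\mathbf e_j^\perp\cdot\nabla m|\circ\Phi_t\ge n^{-C}$.

The variation of $W$ produced by $\alpha e^{i\lambda\varphi}$ solves $\dv(\widetilde m\nabla\delta W)=-\dv(\alpha e^{i\lambda\varphi}\nabla W)$. Hence
$$
\delta W=\frac{i\alpha\,\nabla\varphi\cdot\nabla W}{\lambda\widetilde m|\nabla\varphi|^2}\,e^{i\lambda\varphi}+\mathsf r .
$$
The remainder solves an equation whose source is supported in $\B_2$, is bounded by $n^C$, and has $C^{1/2}$ norm at most $n^C\lambda^{1/2}$. Its value and its gradient at the origin are $O(n^C)$. By Lemma \ref{solver}(ii) and Schauder's estimate, $\|\mathsf r\|_{C^2(\overline\B_1)}\le n^C\lambda^{1/2}$. Therefore
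$$
\delta\cC(\xi)=-\frac{i\lambda\alpha e^{i\lambda\varphi}\det\nabla W}{\widetilde m|\nabla\varphi|^2}\,(\nabla\varphi\cdot\xi)^2\det(\xi,\nabla\varphi)+O(n^C\lambda^{1/2}).
$$
The cubic on the right is a multiple of the angular derivative of $(\nabla\varphi\cdot\xi)^3$. The angular derivative is injective on cubic forms. The cubes of four pairwise independent linear forms are a basis of the cubic forms, and this holds uniformly for the $\nabla\varphi_j$.

Choose $\lambda=n^{C_1}$ with $C_1$ large. By \eqref{det}, at every $(t,y)$ the differential of $z\mapsto\cC\in\R^4$ at $z=0$ has a right inverse of norm at most one. The second derivatives in $z$ and the Lipschitz constant in $(t,y)$ are bounded by $n^{C}$, by the same elliptic estimates. So for $r=n^{-C_2}$ with $C_2$ large, the differential is almost constant on $|z|\le r$. For fixed $(t,y)$, the set where $|\cC|\le2\epsilon$ then has relative measure at most $C(\epsilon/r)^4$. It suffices to consider a net of $(n^C/\epsilon)^3$ points $(t,y)$. We conclude by taking $\epsilon=n^{-C_3}$ with $C_3$ large.
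\end{proof}

\subsubsection*{The map from one scale to the next.}
Fix a smooth function $V_0$ which vanishes on $(-\infty,0]$ and is positive on $(0,\infty)$. We require $0\le V_0'\le1$, and that the higher derivatives be bounded. Let $b\in(0,\frac14)$ be small. Let $V_n$ be the odd function equal to $V_0(x-b)+n^{-2}x$ for $x\ge0$. Denote by $\varpi_n^s$ the flow of $-V_n$, and put $\varpi_n=\varpi_n^1$. Then $e^{-2}\le\varpi_n'\le1$. Consider the maps
$$
\iota_s(y)=\Big(Z^{s-1}\varpi_n^s(y_1),\ \frac{y_2}{Z^{s+1}(\varpi_n^s)'(y_1)}\Big),\qquad0\le s\le1 .
$$
They have Jacobian $Z^{-2}$, and $\iota_0(y)=y/Z$. We fix $Z$, independently of $b$ and $n$, so large that
\begin{equation}\label{contr}
\iota_s(\overline\B_1)\subset\B_1,\qquad\|\nabla\iota_1\|\le1\ \text{ on }\overline\B_1,\qquad\frac1{Z^2\varpi_n'}\le\frac{\varpi_n'}4 .
\end{equation}
For the second condition we use the inequality $(\varpi_n'')^2\le C(1-\varpi_n')$. It holds because $1-\varpi_n'$ is nonnegative on $\R$ and has a bounded second derivative.

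Cutting off the Hamiltonian of this family, we obtain a Hamiltonian diffeomorphism $\Xi_n$, compactly supported in $\B_1$, with $\Xi_n(y/Z)=\iota_1(y)$ for $|y|\le1$. It depends smoothly on the parameter $n^{-2}$, and so has a limit $\Xi_\infty$.

The set where the first component of $\Xi_\infty$ is positive fills half of the annulus $\B_1\setminus\overline\B_{1/Z}$. The same is true of $\{m_*>1\}$. Approximate these two sets by equally many small squares. Two adjacent squares can be exchanged, up to a set of arbitrarily small measure, by a Hamiltonian flow supported in their union. We thus find a fixed Hamiltonian diffeomorphism $\Upsilon$, compactly supported in the annulus, with the following property. In the annulus, the first component of $\Xi_\infty\circ\Upsilon$ has the sign of $m_*-1$ outside a set of measure $b$. We set
$$
\mathcal B_n(y)=\Xi_n\circ\Upsilon(y/Z).
$$
This map equals $\iota_1$ on $\overline\B_1$, and equals $y/Z$ for $|y|\ge Z$.

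Let $n_0$ be large. We start from a smooth function $m_{n_0}^\circ$, independent of $n_0$, with $|m^\circ_{n_0}-1|\le2c_0$ and the following properties.
\begin{itemize}
\item Near $\overline\B_1$ it is a function of $y_1$ with positive derivative, and it is within $c_0b$ of $1+c_0\sgn y_1$ when $|y_1|\ge b/2$.
\item It is homogeneous of degree zero for $|y|\ge2$.
\item Its $L^1$ distance to $m_*$ on $\B_{Z^{j+1}}\setminus\B_{Z^j}$ is at most $bZ^{2j}$, for every $j\ge0$.
\end{itemize}
Let $\Sigma_{n,z}$ denote the ripple of Lemma \ref{generic} at stage $n$. The first state is $m_{n_0}=m_{n_0}^\circ\circ\Sigma_{n_0,z_{n_0}}$.

At stage $n$ we apply Proposition \ref{iso} to $m_n$ and to an isotopy $\Phi_{n,t}$ made of two parts. It goes first from the identity to $\Xi_n\circ\Upsilon$. It then composes on the right with the ripple $y\mapsto Z^{-1}\Sigma_{n+1,z_{n+1}}(Zy)$. This isotopy is bounded in $C^{10}$, and its higher derivatives are bounded by powers of $n$. In the variables of the next stage, the result is
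\begin{equation}\label{rec}
m_{n+1}=m_{n+1}^\circ\circ\Sigma_{n+1,z_{n+1}}\circ(\id+\zeta_n),\qquad m_{n+1}^\circ=m_n\circ\mathcal B_n,
\end{equation}
where $\zeta_n$ satisfies \eqref{zeta}. The parameters $z_n$ and the orders are chosen below, in such a way that $k\ge e^{\sqrt n}$.

\subsubsection*{Estimates of the successive states.}
We verify by induction the hypotheses of Proposition \ref{iso}. As long as $\Gamma_{10}(m_n)$ is bounded by a fixed power of $n$, we can write
\begin{equation}\label{rec2}
m_{n+1}=m_n\circ\mathcal B_n\circ(\id+\zeta_n'),\qquad|\zeta_n'|_{10,1}\le n^{-10}.
\end{equation}
The first three estimates below also apply to $m_{n+1}^\circ$, by taking $\zeta'_n=0$.

\emph{Upper bounds.} Using the operator norm of multilinear forms, put
$$
N_s(n)=\max\Big(\sup_{|y|\le1}\|\nabla^sm_n\|,\ \epsilon_s\sup_{|y|>1}|y|^s\|\nabla^sm_n\|\Big),
$$
where $\epsilon_s>0$ is a small constant. We claim that there are exponents $A_s\ge2$, independent of the order, with $A_1=2$ and the following property. If $N_j(n)\le n^{A_j}$ for $j<s$, then for large $n$
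\begin{equation}\label{Ns}
N_s(n+1)\le(1+n^{-2})N_s(n)+n^{A_s-2}.
\end{equation}
Differentiate \eqref{rec2} $s$ times at a point $y$. Let $y^*$ be the image of $y$, and consider the term containing $\nabla^sm_n(y^*)$.
\begin{itemize}
\item If $|y|\le1$, then $|y^*|\le1$, and we use $\|\nabla\iota_1\|\le1$.
\item If $|y^*|>1$, then $\mathcal B_n$ is locally a dilation, which preserves the weighted norm.
\item If $|y|>1\ge|y^*|$, then $|y|\le2Z$, and the constant is absorbed by $\epsilon_s$.
\end{itemize}
In each case this term contributes at most $(1+C_sn^{-10})N_s(n)$. By \eqref{zeta}, the term containing $\nabla^s\zeta_n$ contributes at most $n^{-3}(1+N_s(n))$. The remaining terms are bounded by a power of $n$, which defines $A_s$. For $s\le10$ this power does not depend on the parameters of the ripples, so the choice of these parameters is not circular. This proves \eqref{Ns}.

By \eqref{Ns}, the bounds $N_s(n)\le n^{A_s}$ propagate for any finite set of indices $s\le s_*$, once $n$ is large. We increase $A_s$, for $s>10$, so that they hold for the first state. They imply \eqref{H1} along the isotopy.

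\emph{Closeness to the checkerboard.} We have $|\varpi_n(x)|\ge e^{-n^{-2}}\min(|x|,b)$, and $\varpi_n$ preserves signs. Follow a point of $\overline\B_1$ with $|y_1|\ge b$ back to the first stage, by means of \eqref{rec2}. It stays in $\B_1$, keeps the sign of $y_1$, and keeps $|y_1|\ge b/2$ if $n_0$ is large. Hence
\begin{equation}\label{jump}
|m_n-1-c_0\sgn y_1|\le c_0b\quad\text{on }\overline\B_1\cap\{|y_1|\ge b\}.
\end{equation}
By the choice of $\Upsilon$, the function $m_n\circ\mathcal B_n$ is within $CZ^2b$ of $m_*$ in $L^1(\B_Z\setminus\B_1)$. The outer annuli are only dilated. The maps $\id+\zeta_n'$ add uniform errors $O(n^{-8})$, whose sum is small. Therefore
$$
\|m_n\circ\Phi_{n,t}-m_*\|_{L^1(\B_r)}\le C+CZ^4b\,r^2,
$$
with $C$ independent of $b$. We fix $b$ small and $r_0$ large, and obtain \eqref{H2} with $\eta/2$.

\emph{Lower bound for the gradient.} Suppose that $|\partial_2m_n|\le n^{-5}\partial_1m_n$ on $\overline\B_1$. For $|y|\le1$, \eqref{rec2} and \eqref{contr} give
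$$
\begin{aligned}
\partial_1m_{n+1}(y)&=\big(\varpi_n'(y_1)+O(n^{-5})\big)\,\partial_1m_n(y^*),\\
|\partial_2m_{n+1}(y)|&\le\big(\tfrac14\varpi_n'(y_1)n^{-5}+O(n^{-10})\big)\,\partial_1m_n(y^*).
\end{aligned}
$$
So the cone condition propagates. Introduce the weight $\mathsf w_n=\max(|V_n|,\frac12bn^{-2})$. We have $\varpi_n'=V_n\circ\varpi_n/V_n$ away from zero, and $\varpi_n'=e^{-n^{-2}}$ on $[-b,b]$. It follows that
$$
\mathsf w_n\varpi_n'\ge e^{-n^{-2}}\,\mathsf w_n\circ\varpi_n .
$$
Moreover $\mathsf w_{n+1}\ge(1-C/n)\mathsf w_n$. A change of $O(n^{-10})$ in its argument multiplies $\mathsf w_n$ by $1+O(n^{-8})$. Consequently
$$
\min_{\overline\B_1}\mathsf w_{n+1}\partial_1m_{n+1}\ge(1-C/n)\min_{\overline\B_1}\mathsf w_n\partial_1m_n .
$$
This gives $\partial_1m_n\ge n^{-C}$ on $\overline\B_1$, with $C$ independent of $n_0$ and of the order. Since $\Phi_{n,t}$ preserves $\overline\B_1$ and is bounded in $C^1$, the first condition in \eqref{H3} holds along the isotopy.

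\emph{Lower bound for the cubic form.} The isotopy $\Phi_{n,t}$ depends on the next parameter $z'=z_{n+1}$. Call a pair $(z,z')$ \emph{good at stage $n$} if the conclusion of Lemma \ref{generic} holds for $m_n^\circ\circ\Sigma_{n,z}\circ\Phi_{n,t}$. Call $z$ \emph{safe at stage $n$} if $(z,z')$ is good for all $z'$ outside a set of relative measure $1/10$.

The preceding estimates show that Lemma \ref{generic} applies to $m_n^\circ$, for each $z'$. By Fubini's theorem, the unsafe values of $z$ have relative measure at most $1/10$. We choose $z_{n_0}$ safe. At the beginning of stage $n$, the parameter $z_n$ is safe, and $m_{n+1}^\circ=m_n\circ\mathcal B_n$ is already known. We can therefore choose $z_{n+1}$ safe at stage $n+1$, and such that $(z_n,z_{n+1})$ is good at stage $n$.

The state $m_n$ differs from $m_n^\circ\circ\Sigma_{n,z_n}$ only through $\zeta_{n-1}$, which is $O(n^Ce^{-\sqrt{n-1}/2})$ in the norm $|\cdot|_{10,1}$. By \eqref{stab}, the second condition in \eqref{H3} holds along the isotopy. This closes the induction.

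\subsubsection*{Passage to the limit.}
We now let the order tend to infinity. We start at stage $n_0$ with the order $M_0$. Suppose that the order $M$ is in use from some stage on, with $N_s(n)\le n^{A_s}$ for $s\le s_*(M)$. If we kept this order for ever, then \eqref{Ns} and an induction on $s$ would give, for every $s$,
$$
N_s(n)\le C_sn^{A_s-1}\qquad\text{for large }n .
$$
Hence, at some later stage, the bounds $N_s(n)\le n^{A_s}$ hold for all $s\le s_*(M+1)$. We take this stage so late that all the preceding arguments apply at the order $M+1$ from then on, with $k\ge e^{\sqrt n}$. At that stage we switch to the order $M+1$. In this way we define all the stages. Their orders $M(n)$ tend to infinity, and their frequencies satisfy $k_n\ge e^{\sqrt n}$.

Return to the original variables. The initial viscosity is $m_{n_0}(Z^{n_0}x_h)$ for $|x_h|\le1$. We join it smoothly to the constant $1$ in $1\le|x_h|\le2$, keeping $|m-1|\le2c_0$. This defines $\rho_0\in C^\infty(\T^3)$. Stage $n$ acts only in $|x_h|\le3k_n^{-21}<1$, and the fluid is at rest near both of its ends. So the stages fit together into a smooth solution on $[0,T)\times\T^3$, with
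$$
T\le\sum_{n\ge n_0}k_n^{-1}\le\varepsilon
$$
if $n_0$ is large.

By \eqref{small}, during stage $n$ we have
$$
\|f\|_{C^{M(n)}}+\|u(t)\|_{W^{1,M(n)}}\le k_n^{-1}.
$$
Thus every derivative of $f$ tends to zero uniformly as $t\to T$, and the extension of $f$ by zero is smooth. For $n_0$ large, the same inequality gives the smallness of $f$ and assertion (i).

Finally, let $t_n$ be the starting time of stage $n$, and let $\ell_n=Z^{-n}$. By \eqref{jump}, the values of $m(t_n)$ at the two points $(\pm\ell_n/2,0,0)$ differ by at least $c_0$. Since $\varrho$ is a diffeomorphism, the oscillation of $\rho(t_n)$ between these points is bounded from below. The inequality
$$
\|\nabla\rho(t)\|_{L^\infty}\le\|\nabla\rho_0\|_{L^\infty}\exp\int_0^t\|\nabla u\|_{L^\infty}\,dt'
$$
shows that $\int_0^T\|\nabla u\|_{L^\infty}\,dt=\infty$. By uniqueness, no smooth solution with these data exists beyond $T$. This proves (ii), and Theorem \ref{main} follows.\hfill$\square$

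\end{document}
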